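\documentclass[11pt,a4paper]{article}
\usepackage[a4paper,hmargin=2.8cm,vmargin=3cm]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\e}{\varepsilon}
\newcommand{\cB}{\mathcal B}
\newcommand{\cP}{\mathcal P}
\newcommand{\cO}{\mathcal O}
\newcommand{\cX}{\mathcal X}
\newcommand{\one}{\mathbf 1}
\newcommand{\step}[1]{\medskip\noindent\textit{#1}}

\title{Non-uniqueness and uniqueness of Lagrangian solutions\\ to the Vlasov-Poisson system with a point charge}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study uniqueness for the three dimensional Vlasov-Poisson system with a point charge when the plasma overlaps the charge, and we show that the answer depends on the sign of the interaction. For an attractive charge, or a point mass in a stellar system, we construct a continuous, compactly supported and arbitrarily small initial density which generates a continuum of energy conserving Lagrangian solutions. The density is spherically symmetric and vanishes at the charge to any prescribed order. For a repulsive charge we prove uniqueness for all bounded integrable densities with sufficient polynomial decay in the velocity, without smallness and without decay at the charge. The counterexample is a cascade of instabilities, driven by resonances between bound Kepler orbits and streams of particles focused by the charge.
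\end{abstract}

\section{Introduction and main results}

This paper concerns the uniqueness of solutions to the Vlasov-Poisson system in $\R^3$,
\begin{equation}\label{VP}
\left\{\begin{aligned}
&\partial_tf+v\cdot\nabla_xf+(E+F)\cdot\nabla_vf=0,\qquad \rho=\int f\,dv,\\
&E(t,x)=\gamma\int\frac{x-y}{|x-y|^3}\rho(t,y)\,dy,\qquad F(t,x)=q\,\frac{x-\xi(t)}{|x-\xi(t)|^3},
\end{aligned}\right.
\end{equation}
coupled with the equation of motion of a point charge,
\begin{equation}\label{newton}
\ddot\xi(t)=q\int\frac{\xi(t)-y}{|\xi(t)-y|^3}\rho(t,y)\,dy .
\end{equation}
Here $f\ge0$ is the phase space density and $\gamma,q\in\{-1,1\}$. The charge is repulsive if $q=1$ and attractive if $q=-1$. The choice $\gamma=1$, $q=-1$ describes an ion among electrons, and $\gamma=q=-1$ a massive body in a star cluster.

Without the charge, compactly supported data give a well posed problem. Global solutions were constructed by Pfaffelmoser \cite{Pf} and by Lions and Perthame \cite{LP}. Weak solutions are unique if they are bounded and compactly supported \cite{R}, if $\rho$ is bounded \cite{L}, or if the $L^p$ norms of $\rho$ grow at most linearly in $p$ \cite{M}. Huang, Wu and Xiong \cite{HWX} recently showed that uniqueness fails for certain bounded data with unbounded velocities, and they identified the critical growth of the velocity moments.

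The model with a repulsive charge is due to Caprino and Marchioro \cite{CM}. In dimension three, Marchioro, Miot and Pulvirenti \cite{MMP} proved global existence and uniqueness for a plasma initially at positive distance from the charge. For overlapping data, Desvillettes, Miot and Saffirio \cite{DMS} obtained weak solutions, and Crippa, Ligabue and Saffirio \cite{CLS} obtained Lagrangian ones. Both papers assume a small plasma charge and finite energy moments
\begin{equation}\label{moments}
\iint\Big(|v|^2+\frac1{|x-\xi(0)|}\Big)^{k/2}f_0\,dx\,dv
\end{equation}
of some order $k>6$. For weak solutions these assumptions were relaxed in \cite{WZ,W}. Uniqueness is raised as an open question in \cite[Section 1]{CLS}; for small regular data it is part of the stability theorem of Pausader, Widmayer and Yang \cite{PWY}.

For an attractive charge, global solutions were constructed in \cite{CMMP} in dimension two, and global weak solutions in \cite{CZW}. Kepka and Widmayer \cite{KW} proved existence, uniqueness and modified scattering for small bounded spherically symmetric data supported on hyperbolic Kepler orbits. Well-posedness for general data, even locally in time, is listed as an open problem in \cite{PWY,KW}.

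We call $(f,\xi)$ a \emph{Lagrangian solution} on $[0,T]$ if
\begin{equation}\label{class}
\int_0^T\sup_x\int\frac{\rho(t,y)}{|x-y|^2}\,dy\,dt<\infty,
\end{equation}
if \eqref{newton} holds, and if $f(t)=Z(t)_\#f_0$ for a flow $Z=(X,V)$ with the following two properties. For almost every $z\in\{f_0>0\}$, the curve $Z(\cdot,z)$ starts at $z$, never meets the charge, and solves $\dot X=V$, $\dot V=(E+F)(t,X)$. Moreover, the image under $Z(t)$ of the Lebesgue measure on $\{f_0>0\}$ is bounded by the Lebesgue measure. The solutions of \cite{CLS} are of this kind.

Our main result shows that an attractive charge destroys uniqueness.

\begin{theorem}\label{thm:main}
Let $q=-1$ and $\gamma=\pm1$. Let $p\ge1$, $0<\sigma\le1/4$ and $\delta_0>0$. There is a spherically symmetric $f_0\in C_c(\R^3\times\R^3)$, supported in a ball of universal radius and satisfying
\[
0\le f_0(x,v)\le\delta_0|x|^p,
\]
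such that \eqref{VP}--\eqref{newton} with data $f_0$ and $\xi(0)=\dot\xi(0)=0$ has a continuum of distinct Lagrangian solutions on $[0,2]$. These solutions coincide on $[0,1]$. They are spherically symmetric, conserve the total energy, and satisfy $\xi\equiv0$ and $\rho(t,x)\le C|x|^{-\sigma}$.
\end{theorem}

Nothing of the kind happens for a repulsive charge.

\begin{theorem}\label{thm:rep}
Let $q=1$ and $\gamma=\pm1$. Assume that $(1+|v|)^6f_0\in L^1$ and that
\begin{equation}\label{decay}
0\le f_0(x,v)\le C(1+|v|)^{-k_0}\qquad\text{for some }k_0>9.
\end{equation}
Then, for every $T>0$ and every initial state of the charge, \eqref{VP}--\eqref{newton} has at most one Lagrangian solution on $[0,T]$.
\end{theorem}

\noindent We comment on these statements.
\begin{enumerate}
\item The datum of Theorem \ref{thm:main} has small mass and finite moments \eqref{moments} for all $k<2p+6$, so it meets the hypotheses of \cite{DMS,CLS}. It generates a unique solution if the charge is removed, or if $\gamma=q=1$. The spatial densities of our solutions are bounded in $L^s$ for all $s<3/\sigma$, and no particle collides with the charge.
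\item Since $\xi\equiv0$, Theorem \ref{thm:main} also applies to the Vlasov-Poisson system in a fixed Kepler potential. It shows that the restriction to hyperbolic orbits cannot simply be dropped from the uniqueness theorem of \cite{KW}.
\item Theorem \ref{thm:rep} answers the question of \cite{CLS} for data satisfying \eqref{decay}, for instance for bounded velocities or Maxwellian tails. In view of \cite{HWX}, some assumption beyond finite moments is to be expected.
\item Our counterexample is continuous but not smooth. We do not decide whether smooth data overlapping an attractive charge can have several solutions.
\end{enumerate}

Here is the mechanism behind Theorem \ref{thm:main}. An attractive charge focuses particles of bounded energy to a density of order $a^{-1/2}$ at distance $a$. We send such particles towards the charge in short \emph{pulses}, one for each period of a bound orbit of size $a$. A long \emph{train} of pulses changes the frequency of that orbit by an amount which depends on its phase. Successive trains act like iterates of a standard map with a large parameter (see \cite{C}), and finitely many of them amplify a phase error by any given power of $1/a$. We put a very light \emph{packet} of particles on orbits for which this error has a definite sign. The packet hands the error over to the last train, which carries it outwards and shifts the arrival time of the trains aimed at a much larger orbit. Infinitely many such levels fit in a finite time interval, so a difference between two solutions can emerge from scale zero.

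The architecture of this argument comes from \cite{HWX}: a hierarchy of beams and packets, a fixed point which selects the packets, and a seed sent to infinitely small scales. There the amplification is produced by beams with unbounded initial velocities. The resonant amplifier and the transfer between levels used here are different, and they work with bounded initial velocities and in spherical symmetry. The proof of Theorem \ref{thm:rep} combines the pointwise energy and the virial argument of \cite{CM,MMP} with the second order structure of the characteristics, which was exploited in \cite{M}.

Section \ref{sec:flows} describes spherically symmetric flows in Kepler coordinates. In Section \ref{sec:ref} we construct a reference solution and estimate the effect of one train. Theorems \ref{thm:main} and \ref{thm:rep} are proved in Sections \ref{sec:main} and \ref{sec:rep}.

\section{Lagrangian flows near an attractive charge}\label{sec:flows}

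Until the end of Section \ref{sec:main} we take $q=-1$ and $\xi\equiv0$, and we shift the time interval to $[-1,1]$. In these sections the letter $C$ and the symbol $O(\cdot)$ refer to absolute constants.

\subsection{Spherically symmetric flows}

Put $r=|x|$, $w=x\cdot v/r$ and $\ell=|x\times v|^2$. On spherically symmetric functions $dx\,dv=4\pi^2dr\,dw\,d\ell$, and we take densities with respect to $dr\,dw\,d\ell$. If $m(t,r)$ is the mass of the plasma in the ball of radius $r$, the characteristics solve
\begin{equation}\label{char}
\dot r=w,\qquad\dot w=\frac\ell{r^3}-\frac1{r^2}+\gamma\frac{m(t,r)}{r^2},\qquad\dot\ell=0.
\end{equation}
The Kepler energy $h=\frac{w^2}2+\frac\ell{2r^2}-\frac1r$ satisfies $\dot h=\gamma mw/r^2$.

Fix a small absolute constant $c_0$. Let $\cX$ be the set of functions $m$ on $[-1,1]\times[0,\infty)$ which are $1$-Lipschitz in each variable and satisfy $0\le m\le c_0r^2$. It is convex, and compact for locally uniform convergence. For $m\in\cX$ and $\ell>0$ we have $|\dot h|\le c_0|w|\le c_0(2h+1/\ell)^{1/2}$, so $h$ stays bounded and $r$ stays away from zero. Hence \eqref{char} has a unique flow on $\{\ell>0\}$. It preserves $dr\,dw\,d\ell$ and depends continuously on $m$.

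We label particles by their state $z$ at time $-1$, and we write $\mu=f_0\,dx\,dv$. If $m\in\cX$ satisfies
\begin{equation}\label{selfc}
m(t,r)=\mu(\{z:r_z(t)<r\})
\end{equation}
and $r^{\sigma-2}\partial_rm$ is bounded, then its flow defines a Lagrangian solution with $\xi\equiv0$. Indeed $\rho=\partial_rm/(4\pi r^2)$, so \eqref{class} holds, and the integral in \eqref{newton} vanishes by symmetry.

\subsection{Kepler coordinates}

For $h\ge0$, let $P(s,h,\ell)$ be the radius of the Kepler orbit at time $s$ after its pericentre. A particle with $h>0$ is described by $h$ and by the time $\tau$ such that $(r,w)=(P,P_s)(t-\tau,h,\ell)$. Differentiating the energy relation with respect to $h$ gives $dr\,dw=d\tau\,dh$. Since $\dot r=w$, system \eqref{char} becomes
\begin{equation}\label{tauh}
\dot h=\gamma m\frac{P_s}{P^2},\qquad\dot\tau=\gamma m\frac{P_h}{P^2}.
\end{equation}

\begin{lemma}\label{lem:P}
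For $0\le h\le4$, $0<\ell\le1$, $|s|\le4$ and $i+k\le2$,
\[
C^{-1}P\le\ell+|s|^{2/3}\le CP,\qquad|\partial_s^i\partial_h^kP|\le CP^{1-3i/2+k}.
\]
As $P+\ell/P\to0$ we have $P\sim c_*|s|^{2/3}$ with $c_*=(9/2)^{1/3}$, $|P_s|\sim(2/P)^{1/2}$ and $P_h\sim P^2/5$.
\end{lemma}

\begin{proof}
In Sundman's time $\varsigma$, defined by $ds=P\,d\varsigma$, we have
\[
P''=1+2hP,\qquad P(0)=\frac\ell{1+\sqrt{1+2h\ell}},\qquad P'(0)=0.
\]
Thus $P$ is smooth in $(s,h,\ell)$ wherever it is positive, up to $h=0$ and $\ell=0$. It is bounded in the given range. The scaling $P(\lambda^{3/2}s,h/\lambda,\lambda\ell)=\lambda P(s,h,\ell)$ reduces all claims to the compact set $\{P=1,\ 0\le h\le C\}$, on which $\ell+|s|>0$. The asymptotics correspond to the points $h=\ell=0$ of this set. They follow from $P=\varsigma^2/2+h\varsigma^4/12+O(h^2)$ and $s=\varsigma^3/6+h\varsigma^5/60+O(h^2)$, valid for $\ell=0$.
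\end{proof}

Next let $a$ be small, put $u=a^{3/2}$, and consider the bound orbits with
\begin{equation}\label{bound}
|2ah+1|\le1/50,\qquad a^2\le\ell\le2a^2.
\end{equation}
They satisfy $a^2/2\le r\le2.1a$ and $|w|\le1/a$. Let $\Omega=(-2h)^{3/2}$ be the frequency and $\phi$ the mean anomaly counted from the apocentre. With $\omega=u\Omega$, Kepler's equation gives $r=aR(\phi,\omega,\ell/a)$, where
\[
R=\omega^{-2/3}(1+\chi\cos\psi),\qquad\phi=\psi+\chi\sin\psi,\qquad\chi=(1-\omega^{2/3}\ell/a)^{1/2}.
\]
Moreover $dr\,dw=\Omega^{-1}d\phi\,dh$. We use the slow variables $\theta=\phi-t/u\in\R$ and $\nu=\Omega-1/u$, and we write $\|\theta\|=\operatorname{dist}(\theta,2\pi\Z)$. System \eqref{char} becomes
\begin{equation}\label{thetanu}
\dot\theta=\nu+\gamma u^{-1}mA_1,\qquad\dot\nu=\gamma u^{-2}mA_2,\qquad(A_1,A_2)=\frac{3\omega^{4/3}}{R^2}(R_\omega,-R_\phi).
\end{equation}
Since $1+\chi\cos\psi\ge a/C$, the functions $R,A_1,A_2$ and their first derivatives in $(\phi,\omega)$ are bounded by $a^{-C}$. Where $R\ge1/4$ they are bounded by $C$.

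\section{The reference solution and useful estimates}\label{sec:ref}

\subsection{Beams and packets}

We choose, in this order, a small absolute constant $\eta$, a large number $Q>p$, the exponent $N=7(Q+3)/\sigma$, an integer $n\ge21N^2/\sigma$, and a small number $\e_0$. We set
\[
\e_j=\e_0^{N^j},\qquad a_j=\e_j^{7/\sigma},\qquad u_j=a_j^{3/2},\qquad\alpha_j=a_j^{1/2-\sigma},\qquad t_j=(n+1)\e_{j+1}.
\]
Then
\begin{equation}\label{param}
a_j\le\e_j^{28},\qquad\alpha_j\le\e_j^7,\qquad\e_{j+1}=a_j^{Q+3},\qquad\e_{j-1}^{2n}\le a_{j+1}^6.
\end{equation}
The constants in $\lesssim$ and $\asymp$ may depend on $\eta,\sigma,Q,n$, but not on $j$ or $\e_0$. The symbol $o(1)$ denotes a quantity which tends to zero with $\e_0$, uniformly in $j$. When a level $j\ge1$ is fixed, we omit the index from $\e,a,u,\alpha$.

Let $\zeta$ be a continuous function with $\one_{[-1/2,1/2]}\le\zeta\le\one_{[-1,1]}$. Given $m\in\cX$, we define two families of particles at each level $j\ge1$. Both are transported by the flow of $m$.

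\medskip\noindent\textbf{The beam $\cB_j$.} For $k=1,\dots,n$ let $I_k=[k\e,k\e+\e^4]$. Select $\lfloor\e^4/(10u)\rfloor$ times $s\in2\pi u\Z$ with $[s-\pi u,s+\pi u]\subset I_k$. The pulse associated with $s$ is the density which at time $s$ equals
\[
\alpha\,\zeta\Big(\frac{\tau-s}{\eta u}\Big)\,\zeta(h-2)\,\zeta\Big(\frac{\ell-2a}{\eta a}\Big).
\]
The pulses in $I_k$ form the $k$-th train, and the $n$ trains form the beam. Each train has the same mass $M_j\asymp\alpha a\e^4=u\e^{-3}$.

\medskip\noindent\textbf{The packet $\cP_j$.} At time $-1$ it has the density
\[
a^Q\,\zeta\Big(\frac\phi a\Big)\,\zeta\Big(\frac\nu{20}\Big)\,\zeta\Big(\frac{2\ell}{a^2}-3\Big)\prod_{k=1}^n\zeta\Big(\frac{\|\theta(k\e)\|}\eta\Big),
\]
where $\theta(k\e)$ is evaluated along the characteristic starting at the given point. We call $\{|\phi|\le a,\ |\nu|\le20,\ a^2\le\ell\le2a^2\}$ the \emph{box} of level $j$.

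\medskip
For a group $\mathcal G$ of particles, $m^{\mathcal G}(t,r)$ denotes its mass in the ball of radius $r$.

\begin{lemma}\label{lem:tubes}
The following bounds hold on $[-1,1]$ for every $m\in\cX$.
\begin{enumerate}
\item[(a)] A particle of the pulse $s$ satisfies
\[
\tfrac12\le h\le4,\qquad r\ge a/2,\qquad r\asymp a+|t-s|^{2/3},\qquad|\tau-s|\le\eta u+C|t-s|r^2.
\]
Its radial velocity changes sign once, and $r>2.5a$ for $|t-s|\ge\pi u$.
\item[(b)] A characteristic starting in the box satisfies \eqref{bound}.
\item[(c)] We have $r^{-1/2}\partial_rm^{\cB_j}+|\partial_tm^{\cB_j}|\lesssim a^{3/2-\sigma}$, $\ \partial_rm^{\cP_j}\lesssim a^{Q+1}$ and $|\partial_tm^{\cP_j}|\lesssim a^Q$.
\end{enumerate}
\end{lemma}

\begin{proof}
As long as $1/2\le h\le4$, Lemma \ref{lem:P} gives $|\dot\tau|\le Cc_0r^2\le1/2$. Thus $t-\tau(t)$ increases at a rate between $1/2$ and $3/2$, and $r$ is comparable to $a+|t-s|^{2/3}$. Consequently $\int|\dot h|\,dt\le Cc_0\int r^{-1/2}dt\le1/4$, and the bounds persist. After rescaling by $u$ and $a$, the trajectory on $|t-s|\le\pi u$ is $O(\eta)$-close to the parabolic orbit $P(\cdot,0,2)$. That orbit is given by $P=1+\varsigma^2/2$ at time $\varsigma+\varsigma^3/6$, and $P(\pi,0,2)>2.8$. This proves (a). Part (b) follows from $|\dot h|\le c_0/a$.

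Different pulses are disjoint in phase space, because their particles turn around at different times. So the density of the beam is at most $\alpha$. At a given $r\ge10a$, it is supported where $\ell\le3a$ and, for each $\ell$, in a set of $w$ of length at most $Cr^{1/2}$. At a given $r\in[a/2,10a]$, it is supported where $|w|\le Ca^{-1/2}$ and, for each $w$, in a set of $\ell$ of length at most $8r^2$. In both cases $\partial_rm^{\cB_j}\le C\alpha ar^{1/2}$. The bound for the packet follows from $|w|\le1/a$ and $\ell\le2a^2$. The time derivatives are fluxes, and they are estimated by multiplying these bounds by the maximal speed.
\end{proof}

\begin{proposition}[Reference solution]\label{prop:ref}
There is $m\in\cX$ which equals the total mass function of the beams and packets it defines. Their total initial density $f_0$ has the properties listed in Theorem~\ref{thm:main}, and $\partial_rm\lesssim r^{2-\sigma}$.
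\end{proposition}

\begin{proof}
By Lemma \ref{lem:tubes}, the mass function $m^{\ge j}$ of all levels $\ge j$ satisfies
\begin{equation}\label{Phi}
m^{\ge j}+r\,\partial_rm^{\ge j}\lesssim\Phi_j(r)\,r^{3/2},\qquad\Phi_j(r):=\min(r,a_j)^{3/2-\sigma}.
\end{equation}
For small $\e_0$, the map $m\mapsto m^{\ge1}$ therefore sends $\cX$ to itself. It is continuous by dominated convergence, since the flow depends continuously on $m$. The Schauder-Tychonoff theorem gives a fixed point.

The function $f_0$ is a uniformly convergent sum of continuous functions. At time $-1$ the beam $\cB_j$ lies in $\{C^{-1}\le r\le C,\ |v|\le C\}$ and has density at most $\alpha_j$. The packet $\cP_j$ lies in $\{a\le r\le3a\}$ and has density at most $a_j^Q$. It starts near the apocentre, so $|v|^2=w^2+\ell/r^2\le C$ on its support. Hence $f_0\le\delta_0|x|^p$ for small $\e_0$.
\end{proof}

\subsection{Perturbed solutions}

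Let $\cO_j$ be the union of the beams of level $>j$. For $t\ge t_j$ its particles move outwards, with $r\asymp t^{2/3}$. Since $a_{j+1}\ll\e_{j+1}^{2/3}\ll a_j^2$, Lemma \ref{lem:tubes} has two consequences.
\begin{enumerate}
\item[(S1)] For $t\ge t_j$, the packets of level $>j$ lie inside all the other particles, and the latter satisfy $r\gtrsim\e_{j+1}^{2/3}$.
\item[(S2)] For $0\le t\le t_j$, all particles of level $>j$ lie inside all particles of level $\le j$.
\end{enumerate}
In both situations the inner group does not feel the outer one, and it acts on the outer one as a constant central mass.

Fix $J\ge1$ and $\beta\in[0,1/4]$. At time $t_J$, replace $h$ by $h+\beta$ for the particles of the last train of $\cB_{J+1}$, keeping $\tau$ and $\ell$. Then let the system evolve self-consistently. We call the result a \emph{perturbed solution} and mark its quantities with a tilde. The symbol $\delta$ denotes the perturbed value minus the reference value, for the same label and time. For every group of particles,
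\begin{equation}\label{dm}
|\delta m^{\mathcal G}(t,r)|\le\mu\big(\{z\in\mathcal G:|r_z(t)-r|\le|\delta r_z(t)|\}\big).
\end{equation}

\begin{lemma}\label{lem:pert}
A perturbed solution exists on $[t_J,1]$, and it satisfies Lemma \ref{lem:tubes}, \eqref{Phi}, {\rm(S1)} and {\rm(S2)}. The trajectories of its beams are uniquely determined and depend continuously on $\beta$. For $j\le J$, the particles of level $\le j$ are unperturbed up to time $t_j$.
\end{lemma}

\begin{proof}
The shift in $h$ preserves volume, so the density of $\cB_{J+1}$ remains at most $2\alpha_{J+1}$. Thus the proof of Lemma \ref{lem:tubes} applies for every trial field on $[t_J,1]$, and the same fixed point theorem gives existence. By (S1), the particles outside the packets of level $>J$ form a closed system at positive distance from the origin. For two such systems, the analogue of \eqref{dm} bounds the difference of the mass functions by twice the maximal difference of the radii. Gronwall's lemma then gives uniqueness and continuous dependence. By (S2), the same argument applies on $[0,t_j]$ to the particles of level $\le j$.
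\end{proof}

\subsection{The effect of one train}

Fix a level $j$. In $\{r\le2.1a\}$ we write $m=m^{\cB_j}+m'$. The first term vanishes unless $r\ge a/2$ and $t\in\bigcup_kI_k$. By Lemma \ref{lem:tubes} and \eqref{param},
\[
m^{\cB_j}+a\,\partial_rm^{\cB_j}\lesssim u^2\e^{-7},\qquad m'+\partial_rm'\le a^Q.
\]
By \eqref{thetanu}, a characteristic starting in the box satisfies
\begin{equation}\label{drift}
|\dot\theta|\le21\ \text{ on }[-1,\e],\qquad|\nu|+|\dot\theta|\lesssim\e^{-3}\ \text{ on }[-1,1].
\end{equation}
In particular $\theta$ varies by $\lesssim\e$ on each $I_k$. The same holds for perturbed solutions.

We first study the exchange of energy between two particles. Let $s$ be the time of a pulse and $I=[s-\pi u,s+\pi u]$. A \emph{synchronized pair} $(A,B)$ consists of a characteristic $A$ starting in the box, with $\|\theta\|\le3\eta$ on $I$, and a particle $B$ of that pulse. Each of them may belong to the reference solution or to a perturbed one. Define
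\[
W(A,B)=\int_I\one_{\{r_B<r_A\}}\frac{\dot r_A}{r_A^2}\,dt .
\]

\begin{lemma}\label{lem:enc}
The radii of a synchronized pair cross exactly twice on $I$. At both crossings $r\asymp a$, and the radial velocities have opposite signs and size $\asymp a^{-1/2}$. Moreover
\[
W(A,B)=\int_I\one_{\{r_B<r_A\}}\frac{\dot r_B}{r_B^2}\,dt.
\]
Let $(\tilde A,\tilde B)$ be a second synchronized pair with the same angular momenta. Suppose that on $I$ we have $|\delta\theta_A|\le6\eta$ and, for some numbers $x,b,\Delta$,
\[
|\delta\theta_A-x|+u|\delta\nu_A|+|\delta\tau_B/u-b|+a|\delta h_B|\le\Delta.
\]
Then, for an absolute constant $\kappa>0$,
\[
a\big(W(\tilde A,\tilde B)-W(A,B)\big)=-\kappa(x+b)+O\big(\eta|x|+\eta|b|+\Delta\big).
\]
\end{lemma}

\begin{proof}
Measure $t-s$ in units of $u$ and $r$ in units of $a$. The curve $r_B$ is $O(\eta)$-close in $C^1$ to $P_0=P(\cdot,0,2)\ge1$. Where $r_A\ge1/2$, the curve $r_A$ is $O(\eta)$-close in $C^1$ to $R_0=R(\cdot,1,0)$. Both model curves are even, with $R_0'<0<P_0'$ on $(0,\pi)$. Also $R_0(0)=2>P_0(0)$ and $R_0(\pi)=0$. So they cross transversally at exactly two times $\pm s_*$, at a radius $r_*$. The actual curves therefore cross at times $t_\pm=\pm s_*+O(\eta)$ and radii $r_\pm=r_*+O(\eta)$. Both integrals equal $a^{-1}(1/r_--1/r_+)$.

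Let $v_A,v_B$ be the mean slopes of $r_A,r_B$ between $t_\pm$ and $\tilde t_\pm$. Then
\[
\delta r_\pm=v_A\,\delta t_\pm+\delta r_A(\tilde t_\pm)=v_B\,\delta t_\pm+\delta r_B(\tilde t_\pm).
\]
We eliminate $\delta t_\pm$ and apply the mean value theorem to $R$ and $P$. This gives
\[
\Big(\frac1{v_A}-\frac1{v_B}\Big)\delta r_\pm=\frac{\delta r_A}{v_A}-\frac{\delta r_B}{v_B}=x+b+O\big(\eta|x|+\eta|b|+\Delta\big).
\]
The factor on the left is $\mp c+O(\eta)$, where $c=1/|R_0'(s_*)|+1/P_0'(s_*)$. The claim follows with $\kappa=2/(cr_*^2)$.
\end{proof}

The amplification factor of a train is
\[
K=3\kappa\e M_j/u\asymp\e^{-2}.
\]
Let $A$ be a characteristic of the reference solution, and $\tilde A$ a characteristic of the reference solution or of a perturbed one. We assume that both start in the box, with the same $\ell$. For their difference we put
\[
x_k=\delta\theta(k\e),\qquad y_k=\e\,\delta\nu(k\e),\qquad d=|\delta\theta|+u|\delta\nu|.
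\]

\begin{lemma}\label{lem:train}
Let $1\le k\le n$, $\|\theta_A(k\e)\|\le\eta$ and $|x_k|\le\eta$. Suppose that, for some $b,\Delta$ with $|b|+\Delta\le1$,
\begin{enumerate}
\item[(a)] $|\delta\tau/u-b|+a|\delta h|\le\Delta$ on $I_k$ for all particles of the $k$-th train;
\item[(b)] $|\delta m'|\le a^{Q/2}\Delta$ on $[k\e,(k+1)\e]\times[a^2/2,2.1a]$.
\end{enumerate}
Put $\Sigma=|x_k|+|y_k|+|b|+\Delta$. Then
\begin{align}
&|\delta\theta-x_k|+u|\delta\nu|\lesssim\e\Sigma\quad\text{on }I_k,\label{tr1}\\
&|\delta\theta|+\e|\delta\nu|\lesssim K\Sigma\quad\text{on }[k\e,(k+1)\e],\label{tr2}\\
&x_{k+1},\ y_{k+1}=\gamma K\big(x_k+b+O(\eta\Sigma+\Delta)\big).\label{tr3}
\end{align}
If {\rm(a)} and {\rm(b)} hold only up to some time, then \eqref{tr1} and \eqref{tr2} hold up to that time.
\end{lemma}

\begin{proof}
By \eqref{dm} and (a), we have $|\delta m^{\cB_j}|\lesssim u^2\e^{-7}\Sigma$ for $t\in I_k$ and $r\le2.1a$. For large $Q$, \eqref{thetanu} therefore gives
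\begin{equation}\label{dtn}
|\delta\dot\theta-\delta\nu|+u|\delta\dot\nu|\lesssim\big(u\e^{-7}\one_{I_k}+a^{Q/4}\big)(d+\Sigma).
\end{equation}
Let $d_*=\sup_{I_k}d$. Since $|I_k|=\e^4$, one integration gives $|\delta\nu|\lesssim\e^{-3}(d_*+\Sigma)$ on $I_k$. A second one gives $|\delta\theta-x_k|+u|\delta\nu|\lesssim\e(d_*+\Sigma)$. Hence $d_*\lesssim\Sigma$, which proves \eqref{tr1}. Integrating \eqref{dtn} after $I_k$ proves \eqref{tr2}.

By \eqref{drift}, $A$ and $\tilde A$ are synchronized with every particle $B$ of the train. The energy that the train gives to $A$ is $\gamma\int W(A,B)\,d\mu(B)$. By Lemma \ref{lem:enc} and \eqref{tr1}, the increment of $\delta h_A$ over $I_k$ is
\[
-\gamma\kappa a^{-1}M_j\big(x_k+b+O(\eta\Sigma+\Delta)\big).
\]
Here the contribution of $m'$, which is at most $a^{Q/4}\Sigma$, has been included in the error. By \eqref{drift}, we have $\delta\nu=-3a^{-1/2}(1+o(1))\,\delta h_A$ at all times. So at the end of $I_k$ the quantity $\e\,\delta\nu$ has the form \eqref{tr3}. By \eqref{dtn}, on the rest of the interval $\delta\nu$ is constant and $\delta\dot\theta=\delta\nu$, up to errors $o(\Sigma)$. This proves \eqref{tr3}.
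\end{proof}

\section{Proof of Theorem \ref{thm:main}}\label{sec:main}

\subsection{The mass of the packets}

The $n$ conditions on the phase remove only a fixed proportion of the box.

\begin{lemma}\label{lem:mass}
We have $\mu(\cP_j)\asymp a_j^{Q+5}$.
\end{lemma}

\begin{proof}
In the box $dr\,dw\asymp a^2d\phi\,d\nu$, so its volume is $\asymp a^5$. Call an interval of length $\eta$ centred at a point of $2\pi\Z$ a \emph{window}. Fix the initial values of $\phi$ and $\ell$. It suffices to find a set of initial frequencies $\nu_0\in[-10,10]$, of measure $\gtrsim1$, for which all the $\theta(k\e)$ lie in windows.

We construct $k$-th generation intervals with the following properties. On each of them $\theta(\e),\dots,\theta(k\e)$ lie in windows, and $\nu_0\mapsto\theta(k\e)$ maps the interval onto a window. Moreover, any two of its points satisfy
\[
|y_k|\le2|x_k|,\qquad0<|x_k|\le2(2K)^{k-1}|\delta\nu_0|.
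\]
Only $m'$ acts on $[-1,\e]$, so $x_1=(1+o(1))\delta\nu_0$ and $y_1=o(x_1)$. Thus there is an interval of the first generation.

On an interval of generation $k$, apply Lemma \ref{lem:train} to two characteristics of the reference solution, with $b=\Delta=0$. We get $x_{k+1},y_{k+1}=\gamma Kx_k(1+O(\eta))$. So $\theta((k+1)\e)$ is strictly monotone there, and its range has length at least $K\eta/2$. The interval therefore contains at least $K\eta/20$ disjoint intervals of generation $k+1$. In the end we have at least $(K\eta/20)^{n-1}$ disjoint intervals, each of length at least $\frac\eta2(2K)^{1-n}$.
\end{proof}

\subsection{From one level to the next}

For a perturbed solution and $0\le j\le J$ we define
\[
e_j=\frac1{M_{j+1}}\Big|\int_{\cO_j}\delta h(t_j)\,d\mu\Big|,\qquad\bar e_j=\e_j^{2n}a_{j+1}^4.
\]
We consider the condition
\begin{equation}\label{cone}
|\delta h(t_j)|\le2e_j,\qquad|\delta\tau(t_j)|\le\e_{j+1}e_j\qquad\text{on }\cO_j.\tag{$\mathrm C_j$}
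\end{equation}

\begin{proposition}\label{prop:step}
Let $1\le j\le J$. If \eqref{cone} holds and $e_j\le\bar e_j$, then $(\mathrm C_{j-1})$ holds and
\[
\frac{e_{j-1}}{\bar e_{j-1}}\ge2\,\frac{e_j}{\bar e_j}.
\]
\end{proposition}

\begin{proof}
We work on $[t_j,t_{j-1}]$, where $t_{j-1}=(n+1)\e$. By (S1) and (S2), the particles of $\cO=\cO_j$, $\cB=\cB_j$ and $\cP=\cP_j$ feel only each other and a central mass which is the same in both solutions. By Lemma \ref{lem:pert}, $\cB$ and $\cP$ are unperturbed at time $t_j$. Put
\[
e=e_j,\qquad M'=M_{j+1},\qquad\lambda=M'e/u.
\]
Note that $\mu(\cO)\asymp M'\le a^Q$.

Let $D_\cO(t)$ and $D_\cB(t)$ be the suprema of $|\delta\tau|+|\delta h|$ over the corresponding group and over $[t_j,t]$. Let $D_\cP(t)$ be the analogous supremum of $|\delta\theta|+\e|\delta\nu|$. These functions are continuous. We argue as long as
\begin{equation}\label{boot}
D_\cO+D_\cB+D_\cP\le a_{j+1}^3.
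\end{equation}
Step 3 will show that this holds on the whole interval.

\step{Step 1: Upper bounds for the beams.} Under \eqref{boot} we have $|\delta r|=o(r)$ on $\cO\cup\cB$. By \eqref{tauh}, Lemma \ref{lem:P} and \eqref{Phi}, these particles satisfy
\[
\Big|\delta\dot\tau-\gamma\,\delta m(t,\tilde r)\frac{\tilde P_h}{\tilde r^2}\Big|+r^{5/2}\Big|\delta\dot h-\gamma\,\delta m(t,\tilde r)\frac{\tilde w}{\tilde r^2}\Big|\lesssim\Phi_j(r)\big(|\delta\tau|+|\delta h|\big),
\]
where $|\tilde P_h|\lesssim r^2$ and $|\tilde w|\lesssim r^{-1/2}$. Along their trajectories $\Phi_j\le\alpha$ and
\[
\int\Phi_j(r)r^{-5/2}dt\lesssim\int_0^\infty\Phi_j(r)r^{-2}dr\lesssim\alpha.
\]
From \eqref{dm} and Lemma \ref{lem:tubes}(c) we get
\begin{equation}\label{crude}
|\delta m^\cO|\lesssim\Phi_jD_\cO,\qquad|\delta m^\cB|\lesssim\Phi_jD_\cB,\qquad|\delta m^\cP|\le a^{Q-C}D_\cP\,\one_{\{a^2/2\le r\le2.1a\}}.
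\end{equation}
The particles of $\cO$ have $r>2.5a$ for $t\ge2u$, because $c_*2^{2/3}>2.6$. Hence on $\cO$
\begin{equation}\label{O}
|\delta h(t)-\delta h(t_j)|+t^{-1}|\delta\tau(t)-\delta\tau(t_j)|\lesssim\alpha(D_\cO+D_\cB)(t)+a^{Q-C}D_\cP(\min(t,2u)).
\end{equation}
On $\cB$, with $g=\gamma(\delta m^\cO+\delta m^\cP)(t,\tilde r(t))$, we obtain
\begin{equation}\label{B}
\Big|\delta\tau(t)-\int_{t_j}^tg\frac{\tilde P_h}{\tilde r^2}\Big|+\Big|\delta h(t)-\int_{t_j}^tg\frac{\tilde w}{\tilde r^2}\Big|\lesssim\alpha D_\cB(t).
\end{equation}

We need a better bound than \eqref{crude} for the action of $\cO$ on $\cB$. Let $z'\in\cO$, and let $z$ belong to the $k$-th train of $\cB$. By Lemmas \ref{lem:P} and \ref{lem:tubes}, in both solutions
\[
r_{z'}=c_*t^{2/3}+o(\e^{2/3}),\qquad r_z=c_*|t-k\e|^{2/3}+o(\e^{2/3}).
\]
So these curves meet only at times $(1+o(1))k\e/2$, and their velocities there are $(1+o(1))(2/r)^{1/2}$ in size and opposite in sign. Let $t_c$ and $\tilde t_c$ be the unique times at which $\tilde r_z$ meets $r_{z'}$ and $\tilde r_{z'}$. Then
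\begin{equation}\label{cross}
\delta m^\cO(t,\tilde r_z(t))=\int_\cO\big(\one_{\{t<\tilde t_c\}}-\one_{\{t<t_c\}}\big)\,d\mu(z').
\end{equation}
The integrand vanishes unless $|\tilde r_z-r_{z'}|\le|\delta r_{z'}|$. Up to time $t$, this happens on a set of times of measure $\lesssim D_\cO(t)$. Thus $\delta m^\cO$ contributes $\lesssim M'D_\cO$ to the first integral in \eqref{B}, and $\lesssim\e^{-5/3}M'D_\cO$ to the second.

We now combine \eqref{O}, \eqref{B} and \eqref{cone}, and absorb the small terms. This gives
\begin{equation}\label{upper}
\begin{gathered}
D_\cO\lesssim e+a^{Q-C}D_\cP,\qquad D_\cB\lesssim\e^{-5/3}u\lambda+a^{Q-C}D_\cP,\\
|\delta\tau|/u+a|\delta h|\lesssim\lambda+a^{Q-C}D_\cP\quad\text{on }\cB.
\end{gathered}
\end{equation}

\step{Step 2: The packet before the first train.} By \eqref{drift} and \eqref{boot}, the particles of $\cP$ satisfy $\|\theta\|\le2\eta$ on $[0,\e]$ in both solutions. Use the units $u$ and $a$, and restrict to $t\le2u$. Then their radii are close to the decreasing curve $R_0\ge1$, and the radii of $\cO$ are close to the increasing curve $c_*t^{2/3}$. So each pair crosses once, at $r\asymp a$ and with relative speed $\asymp a^{-1/2}$. Arguing as for \eqref{cross}, and using \eqref{O}, \eqref{upper} and \eqref{cone}, we find along every perturbed trajectory of $\cP$
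\[
\int|\delta m^\cO|\,dt\lesssim M'\sup_{\cO,\ t\le2u}\big(|\delta\tau|+a^{5/2}|\delta h|\big)\lesssim M'u\alpha e+a^{Q-C}D_\cP.
\]
At these crossings $A_1$ and $A_2$ are bounded. On $[t_j,\e]$, all other contributions to $\delta\dot\theta-\delta\nu$ and $\delta\dot\nu$ in \eqref{thetanu} are at most $a^{Q-C}D_\cP$. Therefore
\begin{equation}\label{early}
D_\cP(\e)\lesssim u^{-2}M'u\alpha e=\alpha\lambda\le\e^7\lambda.
\end{equation}

\step{Step 3: Upper bounds for the packet.} For $t\ge\e$ and $a^2/2\le r\le2.1a$ we have $\delta m'=\delta m^\cP$. By \eqref{crude} and \eqref{upper}, Lemma \ref{lem:train} applies to every particle of $\cP$ with
\begin{equation}\label{Delta}
b=0,\qquad\Delta\lesssim\lambda+a^{Q/4}D_\cP((k+1)\e).
\end{equation}
Since $Ka^{Q/4}=o(1)$, estimate \eqref{tr2} gives $D_\cP((k+1)\e)\lesssim K(D_\cP(k\e)+\lambda)$. Hence
\begin{equation}\label{DP}
D_\cP((k+1)\e)\lesssim K^k\lambda\qquad(1\le k\le n).
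\end{equation}
All these bounds hold up to any time until which \eqref{boot} is valid. They show that the left side of \eqref{boot} is $\lesssim\e^{-2n}e\le a_{j+1}^4$. By continuity, \eqref{boot} holds on all of $[t_j,t_{j-1}]$.

\step{Step 4: The delay of the first train.} Let $z$ belong to the first train, and put $r_c=c_*(\e/2)^{2/3}$. For $t\le\e$, \eqref{O} shows that on $\cO$
\[
|\delta h(t)-\delta h(t_j)|+|\delta\tau(t)|\lesssim\e^7e.
\]
By Lemma \ref{lem:P}, near the crossing with $z$ we have $\delta r_{z'}=\frac15r_c^2\big(\delta h_{z'}(t_j)+o(e)\big)$. The relative speed there is $2(1+o(1))(2/r_c)^{1/2}$, so
\[
\tilde t_c-t_c=-\frac{r_c^{5/2}}{10\sqrt2}\big(\delta h_{z'}(t_j)+o(e)\big).
\]
Also $\tilde P_h/\tilde r^2=1/5+o(1)$ for the particle $z$ at these times. We insert \eqref{cross} in \eqref{B}. On $I_1$ the remaining terms are $\lesssim\e^5u\lambda$, by \eqref{upper} and \eqref{DP}. It follows that on $I_1$, for every particle of the first train,
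\[
|\delta\tau/u-b|+a|\delta h|=o(|b|),\qquad b:=-\frac{\gamma r_c^{5/2}}{50\sqrt2\,u}\int_\cO\delta h(t_j)\,d\mu,\qquad|b|\asymp\e^{5/3}\lambda.
\]

\step{Step 5: Amplification.} Apply Lemma \ref{lem:train} with $k=1$, this value of $b$, and $\Delta=o(|b|)$. By \eqref{early} we have $|x_1|+|y_1|=o(|b|)$, and therefore
\[
x_2,\ y_2=\gamma Kb\,(1+O(\eta))\qquad\text{on }\cP.
\]
Suppose that $k\ge2$, $|y_k|\le2|x_k|$ and $|x_k|\asymp K^{k-1}|b|$. Since $K|b|\asymp\e^{-1/3}\lambda$, estimate \eqref{DP} shows that the number $\Delta$ in \eqref{Delta} is $o(|x_k|)$. So \eqref{tr3} gives $x_{k+1},y_{k+1}=\gamma Kx_k(1+O(\eta))$. By induction, $x_n$ has the same sign on all of $\cP$, and $|x_n|\asymp K^{n-1}|b|$. Define
\[
e'=\frac\kappa a\Big|\int_\cP x_n\,d\mu\Big|.
\]
Lemma \ref{lem:mass}, the bound $M'\gtrsim a_{j+1}^{3/2}$ and \eqref{param} give
\begin{equation}\label{gain}
e'\asymp a^{Q+4}K^{n-1}\e^{5/3}\frac{M'}u\,e,\qquad\text{so that}\qquad e'\ge2\e^{-2n}a_{j+1}^2e\ge\e^{-7}e.
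\end{equation}

\step{Step 6: The energy carried away by the last train.} A particle $\tilde B$ of the perturbed $k$-th train is synchronized with all particles of $\cP$ in both solutions. The transversality in Lemma \ref{lem:enc} gives
\[
\int|\delta m^\cP(t,\tilde r_B)|\,dt\lesssim u\,\mu(\cP)\sup_{\cP\times I_k}\big(|\delta\theta|+u|\delta\nu|\big),
\]
and the integrand is supported where $\tilde r_B\asymp a$. By \eqref{tr1} and Step 5, the right side is $\lesssim a^{5/2}e'$ for $k=n$, and $\lesssim\e^2a^{5/2}e'$ for $k<n$. For $k=n$ we also apply Lemma \ref{lem:enc} to the pairs $(A,\tilde B)$ and $(\tilde A,\tilde B)$. Together with \eqref{tr1} it gives
\[
\int\delta m^\cP(t,\tilde r_B)\frac{\tilde w_B}{\tilde r_B^2}\,dt=-\int_\cP\big(W(\tilde A,\tilde B)-W(A,\tilde B)\big)\,d\mu=(1+O(\eta))\frac\kappa a\int_\cP x_n\,d\mu.
\]

We use these estimates in \eqref{B}, in place of the last bound in \eqref{crude}. At time $t_{j-1}$ we get $D_\cB\lesssim e'+\e^{-5/3}M'D_\cO$. By \eqref{O} and \eqref{early}, we also have $D_\cO\lesssim e+\alpha D_\cB$. In view of \eqref{gain}, it follows that $D_\cB\lesssim e'$ and $D_\cO\lesssim\e^7e'$. Using \eqref{B} once more, we obtain at time $t_{j-1}$:
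\begin{itemize}
\item $|\delta\tau|\lesssim\e^7e'$ on $\cO_{j-1}=\cO\cup\cB$;
\item on the last train of $\cB$, $\delta h$ has a constant sign and $|\delta h|=(1+O(\eta))e'$;
\item $|\delta h|\lesssim\e^2e'$ on the rest of $\cO_{j-1}$, whose mass is $\lesssim M_j$.
\end{itemize}
Hence $e_{j-1}=(1+O(\eta))e'$, and $(\mathrm C_{j-1})$ holds. Finally, \eqref{gain} and \eqref{param} give
\[
e_{j-1}\ge a_{j+1}^6\frac{e_j}{\bar e_j}\ge2\bar e_{j-1}\frac{e_j}{\bar e_j}.\qedhere
\]
\end{proof}

\subsection{Conclusion of the proof of Theorem \ref{thm:main}}

Fix $J$ and let $\beta$ vary in $[0,\bar e_J]$. By construction $e_J=\beta$ and $(\mathrm C_J)$ holds. By Lemma \ref{lem:pert}, the numbers $e_0,\dots,e_J$ are continuous functions of $\beta$ which vanish at $\beta=0$. Let $\beta_*$ be the least $\beta$ for which $e_j=\bar e_j$ for some $j$. For $\beta=\beta_*$, Proposition \ref{prop:step} applies successively to $j=J,\dots,1$. It gives $e_j/\bar e_j\le2^{-j}e_0/\bar e_0$, so the index for which equality holds is $j=0$. Consequently $e_0$ takes every value in $[0,\bar e_0]$ as $\beta$ varies in $[0,\beta_*]$.

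Fix $c\in[0,\bar e_0]$. For each $J$ choose a perturbed solution with $e_0=c$. Let $m_J$ be its mass function, which equals $m$ for $t<t_J$. It satisfies the bounds defining $\cX$, except for a jump of size at most $M_{J+1}$ at time $t_J$. Along a subsequence, $m_J$ converges locally uniformly to some $m_c\in\cX$. We have $m_c=m$ on $[-1,0]$ and $\partial_rm_c\lesssim r^{2-\sigma}$.

A given particle does not belong to $\cB_{J+1}$ when $J$ is large. Its trajectory is then a characteristic of $m_J$ on all of $[-1,1]$, and it converges to the characteristic of $m_c$ with the same initial point. Hence \eqref{selfc} passes to the limit, and $m_c$ defines a Lagrangian solution $f_c$ with initial datum $f_0$. The beams have $1/2\le h\le4$ and the packets have $h<0$. Dominated convergence therefore gives
\[
\Big|\iint\max(h,0)\,\big(f_c-f\big)(t_0)\,dx\,dv\Big|=M_1c,
\]
where $f$ is the reference solution. So the solutions $f_c$ are pairwise distinct.

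It remains to check conservation of energy. In spherical symmetry the total energy is
\[
\int h_z\,d\mu(z)+\frac\gamma2\iint\frac{d\mu(z)\,d\mu(z')}{\max(r_z,r_{z'})}.
\]
The measure $\partial_rm_c$ has no atoms, so the time derivatives of the two terms are $\pm\gamma\int m_c\,w\,r^{-2}d\mu$. All these integrals converge absolutely by Lemma \ref{lem:tubes}. Thus the energy is constant, and the proof is complete.\qed

\section{Proof of Theorem \ref{thm:rep}}\label{sec:rep}

The notation of the previous three sections is no longer in force. Consider two Lagrangian solutions with $q=1$ and the same data, the second one marked with a tilde. Constants may depend on both solutions and on $T$. The relative position $Y=X-\xi$ and the relative velocity $U=\dot Y$ satisfy
\[
\ddot Y=\mathcal K(Y)+G(t,Y),\qquad\mathcal K(y)=\frac y{|y|^3},\qquad G(t,y)=\int\big(\gamma\mathcal K(y-Y_z)+\mathcal K(Y_z)\big)f_0(z)\,dz.
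\]
By \eqref{class}, there is $\Gamma\ge1$ such that $\int_0^T\|G\|_\infty dt\le\Gamma$ for both solutions. The quantity $p=(|U|^2+2/|Y|)^{1/2}$ satisfies $|\dot p|\le|G|$, so $|p-p_0|\le\Gamma$, where $p_0=p(0)$. We give each label the weight $A=\Gamma+|U(0)|$.

\step{Step 1: Escape from the charge.} Let $c$ be a small absolute constant. Suppose that $\Gamma\le cp_0$ and that $Y\cdot U\ge-cp_0|Y|$ at some time $s$. We claim that
\begin{equation}\label{escape}
|Y(t)|\gtrsim p_0^{-2}+p_0(t-s)\qquad\text{for }t\ge s.
\end{equation}
Put $r_0=|Y(s)|\ge1/(2p_0^2)$. We have $|Y|\le r_0+2p_0(t-s)$ and
\[
\frac d{dt}(Y\cdot U)=|U|^2+\frac1{|Y|}+Y\cdot G\ge\frac{p_0^2}8-|Y||G|.
\]
Two integrations give $|Y|^2\ge r_0^2-4cp_0r_0(t-s)+(\frac18-2c)p_0^2(t-s)^2$, which proves \eqref{escape}.

It follows that for each label there is a Lipschitz function $\Theta\ge1$ on $[0,T]$ such that
\begin{equation}\label{Theta}
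|\mathcal K(Y)-\mathcal K(\tilde Y)|\le\Theta^2|Y-\tilde Y|,\qquad\exp\int_0^T\Big(\Theta+\frac{(\dot\Theta)_+}\Theta\Big)dt\lesssim A^6.
\end{equation}
Indeed, the first inequality holds if $\Theta$ exceeds a large multiple of $|Y|^{-3/2}+|\tilde Y|^{-3/2}$. Let $\vartheta(t)=(p_0^{-2}+p_0|t|)^{-3/2}$, so that $\int_\R\vartheta=4$ and $\vartheta\le p_0^3$. There are three cases.
\begin{itemize}
\item If $cp_0<\Gamma$, then $|Y|,|\tilde Y|\gtrsim1$, and we take $\Theta$ constant.
\item If $cp_0\ge A$, then \eqref{escape} holds with $s=0$. We take $\Theta=C\max(1,\vartheta)$, which is nonincreasing.
\item Otherwise, let $s$ and $\tilde s$ be times at which $|Y|$ and $|\tilde Y|$ are minimal. We apply \eqref{escape} forwards and backwards from these times and take $\Theta=C\max(1,\vartheta(t-s),\vartheta(t-\tilde s))$. The total increase of $\log\Theta$ is at most $6\log p_0$, and $p_0\lesssim A$.
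\end{itemize}

\step{Step 2: The spatial density.} Let $\rho_*$ be the spatial density of $Z(t)_\#(A^6f_0)$. Its mass is finite. We claim that
\begin{equation}\label{rhostar}
\|\rho_*(t)\|_\infty\lesssim1/t.
\end{equation}
If $p_0\le A/c+t^{-1/3}$, then $|U(t)|\lesssim A+t^{-1/3}$. In the opposite case $|Y(0)|\lesssim p_0^{-2}\le t^{2/3}$, and \eqref{escape} gives $|Y(s)|\gtrsim s^{2/3}$. Hence
\[
|Y(t)-tU(t)|\le|Y(0)|+\int_0^ts\big(|Y|^{-2}+|G|\big)\,ds\lesssim t^{2/3}+t\Gamma.
\]
So at a given time and position, the particles with $2^i\le A<2^{i+1}$ have velocities in two balls of radius $\lesssim2^i+t^{-1/3}$. By \eqref{decay} and the incompressibility of the flow, their phase space density is $\lesssim2^{-ik_0}$. Therefore $\rho_*\lesssim\sum_{i\ge0}2^{i(6-k_0)}(2^{3i}+1/t)$, which proves \eqref{rhostar}. The same bound holds for the second solution.

\step{Step 3: The difference of the fields.} Put $\delta=\tilde Y-Y$ and $D(t)=\operatorname{ess\,sup}_zA^{-6}|\delta|$. We have $|\ddot\delta|\le\Theta^2|\delta|+\|G\|_\infty+\|\tilde G\|_\infty$. Gronwall's lemma for $|\dot\delta|+\Theta|\delta|$, together with \eqref{Theta}, gives $|\dot\delta|\lesssim A^6$. Hence $D(t)\lesssim t$.

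For $l>0$ let $\mathcal K_l(y)=y/\max(|y|,l)^3$. Then $|\mathcal K-\mathcal K_l|\le|y|^{-2}\one_{\{|y|<l\}}$ and
\[
|\mathcal K_l(y)-\mathcal K_l(y')|\lesssim|y-y'|\big(\max(|y|,l)^{-3}+\max(|y'|,l)^{-3}\big).
\]
We take $l=\e t$ with $\e$ small, integrate over the labels and use \eqref{rhostar}. This gives
\[
|\tilde G(t,\tilde Y)-G(t,Y)|\le\beta^2(|\delta|+D)+C\e,\qquad\beta(t)^2=\frac Ct\log\frac1{\e t}.
\]

\step{Step 4: Conclusion.} The function $\beta$ is decreasing, and $B(t)=\int_0^t\beta\lesssim\sqrt{\log(1/\e)}$. The quantity $\mathcal N=|\dot\delta|+(\Theta+\beta)|\delta|$ tends to zero as $t\to0$, and it satisfies
\[
\dot{\mathcal N}\le\Big(\Theta+\frac{(\dot\Theta)_+}\Theta+\beta\Big)\mathcal N+\beta^2D+C\e.
\]
We integrate this inequality, use \eqref{Theta}, divide by $A^6$ and take the supremum over the labels. The bounded function $g=\beta D\exp(-B)$ then satisfies $g(t)\le C\int_0^t(\beta g+\e)\,ds$. By Gronwall's lemma,
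\[
D(t)\lesssim\e\exp\big(C\sqrt{\log(1/\e)}\big).
\]
Letting $\e\to0$ gives $Y=\tilde Y$. Then \eqref{newton} gives $\xi=\tilde\xi$, and the two solutions coincide.\qed

\end{document}
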